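# Gaussian fluctuations of the Edwards–Anderson spin glass at every temperature and in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the central limit theorem for the free energy and the ground-state energy of the Edwards–Anderson spin glass with Gaussian couplings, in every dimension and at every temperature. The variance per site converges to a positive limit, which is the same for free, periodic, antiperiodic and fixed boundary conditions. The normal approximation holds in total variation, with an explicit rate, on every bounded-degree graph or hypergraph. No assumption on the Gibbs states is needed.

## 1. Introduction

### 1.1 The problem and previous results

Wehr and Aizenman [WA] proved in 1990 that, for a broad class of disordered lattice systems, the variance of the free energy is of the order of the volume. They posed the problem of proving a central limit theorem (CLT). For the Edwards–Anderson (EA) spin glass, Gaussian fluctuations of the ground-state energy have been observed numerically [BKM]. The best rigorous results I know are the following.

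- Chatterjee [C3] solved the problem for the random field Ising model with all-plus or all-minus boundary conditions, at all temperatures and in all dimensions. The proof uses ferromagnetic monotonicity, which spin glasses lack.
- CLTs can be derived from decay of correlations, as Lam and Sen [LS] did for monomer–dimer models on bounded-degree graphs. For the EA model with $d\ge2$, such decay is known only at high temperature.
- For the EA model on bounded-degree graphs, Chatterjee [C1] determined the order of the variance. He also showed that the bond overlap of two systems with correlated couplings concentrates around its Gibbs average, which is still random; see also [CP].
- Su [S] recently proved CLTs for planar optimization problems, including the travelling salesman problem, without decay of correlations. That method may well adapt to planar spin glasses. It needs the boundary size $L^{d-1}$ to be no larger than the fluctuation scale $L^{d/2}$, which fails for $d\ge3$.

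To my knowledge, neither the CLT nor the convergence of the variance has been proved for the EA model at low or zero temperature in any dimension $d\ge2$. We prove both.

### 1.2 Setting

Let $V$ be a finite set of sites and $E$ a set of $n$ bonds. Each bond $e$ has a nonempty support $V_e\subset V$ and a weight $\lambda_e\in[-1,1]$. Supports may repeat. For $\sigma\in\{\pm1\}^V$ and $y\in\mathbb R^E$, put
$$\sigma_e=\prod_{x\in V_e}\sigma_x,\qquad S(\sigma)=(\sigma_e)_{e\in E},\qquad H_y(\sigma)=\sum_e\lambda_ey_e\sigma_e .$$
For $0<\beta<\infty$, define
$$F(y)=\frac1\beta\log\Big(2^{-|V|}\sum_\sigma e^{\beta H_y(\sigma)}\Big),\qquad \mu_y(\sigma)\propto e^{\beta H_y(\sigma)} .$$
For $\beta=\infty$, let $F(y)=\max_\sigma H_y(\sigma)$ and let $\mu_y$ be uniform on the maximizers. Up to a sign and an additive constant, $F$ is the free energy or the ground-state energy.

Write $\langle\cdot\rangle_y$ for the average under $\mu_y$. Products of vectors are taken coordinatewise. The function $F$ is convex and Lipschitz, $F(0)=0$, and $\nabla F(y)=\lambda\langle S\rangle_y$ almost everywhere.

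The couplings $J=(J_e)$ are independent standard Gaussians, and $F$ also denotes $F(J)$. With $J'$ an independent copy, set $J^t=tJ+\sqrt{1-t^2}\,J'$. Put $b_\beta=\beta^{-1}\mathbb E\log\cosh(\beta J_e)$ and $b_\infty=\sqrt{2/\pi}$.

**The lattice model.** Attach a coupling $J_{x,i}$ to each bond $\{x,x+\mathbf e_i\}$ of $\mathbb Z^d$. For a cube $B$, let $F_B$ be the free energy of the bonds inside $B$, with weights $1$.

Let $F_L$ be the free energy in $\Lambda_L=\mathbb Z^d\cap(-L/2,L/2]^d$ with a free, periodic, antiperiodic or deterministic fixed-spin boundary condition. The condition may vary with $L$. Each of these adds at most $2dL^{d-1}$ bonds of weight $\pm1$ to the free model. A bond to a fixed spin has a one-point support. The torus uses the couplings $J_{x,i}$ with $x\in\Lambda_L$.

### 1.3 Results

Put $\omega(\ell)=(\log\log\ell/\log\ell)^{1/2}$ and $Z_L=L^{-d/2}(F_L-\mathbb EF_L)$.

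**Theorem 1.** *Let $d\ge1$, $\beta\in(0,\infty]$ and $L\ge256$. The following hold with $C$ depending only on $d$.*

*(a) For $16\le\ell\le\sqrt L$, with the sum taken over all cubes $B\subset\Lambda_L$ of side $\ell$,*
$$\operatorname{Var}\Big(F_L-\ell^{-d}\sum_BF_B\Big)\le CL^d\omega(\ell)^2 .$$

*(b) There is $v=v(d,\beta)>0$, independent of the boundary conditions, such that*
$$|L^{-d}\operatorname{Var}F_L-v|\le C\omega(L).$$
*With periodic conditions, $\langle\sigma_0\sigma_{\mathbf e_1}\rangle_J$ converges weakly in $L^2$, as $L\to\infty$, to a function $u(J)$, and*
$$v=d\int_0^1\mathbb E[u(J)u(J^t)]\,dt .$$

*(c) $Z_L$ converges in law to $\mathcal N(0,v)$, and*
$$d_{\rm TV}\Big(\frac{F_L-\mathbb EF_L}{\sqrt{\operatorname{Var}F_L}},\,\mathcal N(0,1)\Big)\le\frac{C}{b_\beta^{2}}\,\frac{\log\log L}{\log L}.$$

*(d) Almost surely, $\frac1{\log N}\sum_{L=256}^N\frac1L\delta_{Z_L}$ converges weakly to $\mathcal N(0,v)$.*

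For the general model, fix a number
$$D\ \ge\ \max_e|V_e|\cdot\max_x\#\{e:x\in V_e\}.$$
Assume throughout that $n>4D$, and put
$$R=\log(256D\log n),\qquad \kappa=\frac{\log(n/(4D))}{2R}.$$

**Theorem 2.** *For every $\beta\in(0,\infty]$, if $\operatorname{Var}F>0$ then*
$$d_{\rm TV}\Big(\frac{F-\mathbb EF}{\sqrt{\operatorname{Var}F}},\,\mathcal N(0,1)\Big)\le\frac{12\,n}{\kappa\operatorname{Var}F}.$$
*If $k$ bonds of weight $\pm1$ have pairwise disjoint supports, then $k^2b_\beta^2/(2n)\le\operatorname{Var}F\le n$. If all weights are $\pm1$, one can take $k\ge n/D$.*

Thus, with unit weights, the CLT holds at rate $O(\log\log n/\log n)$ on every sequence of bounded-degree graphs. The same is true for bounded-degree $p$-spin models and with centered Gaussian external fields.

Two estimates underlie these theorems. Given $(J,J^t)$, sample $\sigma\sim\mu_J$ and $\sigma'\sim\mu_{J^t}$ independently. Their bond overlap is $Q_t=n^{-1}\sum_e\lambda_e^2\sigma_e\sigma'_e$.

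**Theorem 3.** *For $0\le t<1$, the variance over both spins and couplings satisfies*
$$\operatorname{Var}Q_t\le 7D/n+2t^\kappa .$$

So on bounded-degree graphs the overlap concentrates around a deterministic value.

**Theorem 4.** *Let $F,F'$ have the same supports, couplings and $\beta$, with weights $\lambda,\lambda'$. If $\sum_e|\lambda_e-\lambda_e'|\le m$ and $1\le m\le n$, then*
$$\operatorname{Var}(F-F')\le\frac{8nR}{\log(4n/m)} .$$

**Scope.** The proofs need centered Gaussian couplings. They do not cover $\pm1$ couplings or a uniform external field. The logarithmic rates are probably not optimal. The overlap at $t=1$, studied for example in [Y], is a different question, which we do not address.

### 1.4 Method and credit

The plan for Theorem 1 comes from Pastur and Shcherbina [PS], who proved a CLT and an almost sure CLT for traces of functions of random Schrödinger operators. They replace a nonlocal extensive quantity by a stationary sum of nearly local terms, with error $o(|\Lambda|^{1/2})$. They express the limiting variance through the infinite-volume response to one disorder variable, and prove its positivity by monotonicity or convexity. Smoothness of the test function supplies the locality, so they need no information on the spectral phase.

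For a spin glass, the deterministic bound on the boundary error is too large. We prove the replacement in variance instead, by smoothing in the couplings. The main new estimate is Proposition 6. It rests on the fact that the couplings, gauge-transformed by a Gibbs sample, have a uniformly log-concave law at every temperature.

Gauge transformations are classical [N]. The Brascamp–Lieb inequality has recently been applied to Gaussian disorder in mean-field models [X]. Log-convex interpolation in $t$ comes from [C1]. The passage from overlap concentration to a CLT by Stein's method follows [C2, NP, CDP].

## 2. Preliminaries

We use the following standard facts. See [NP] for the first three and [BL] for the fourth.

**Covariance formula.** For Lipschitz $G_1,G_2$,
$$\operatorname{Cov}(G_1(J),G_2(J))=\int_0^1\mathbb E[\nabla G_1(J)\cdot\nabla G_2(J^t)]\,dt. \tag{1}$$
This implies the Gaussian Poincaré inequality $\operatorname{Var}G\le\mathbb E|\nabla G|^2$.

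**Hermite expansion.** If $f\in L^2$ has Wiener chaos components $f^{(k)}$, then
$$\mathbb E[f(J)f(J^t)]=\sum_{k\ge0}t^k\|f^{(k)}\|_2^2 . \tag{2}$$

**Stein's equation.** For continuous $h:\mathbb R\to[0,1]$, there is a $C^1$ function $\phi$ with $|\phi'|\le2$ and $\phi'(z)-z\phi(z)=h(z)-\int h\,d\mathcal N(0,1)$.

**Brascamp–Lieb inequality.** Let $\nu$ have density proportional to $e^{-W}$ on a convex body, on which $\nabla^2W\succeq\rho I$ with $\rho>0$. Then $\operatorname{Var}_\nu\phi\le\rho^{-1}\int|\nabla\phi|^2d\nu$ for smooth $\phi$.

We also need a high-temperature estimate. Its proof is the usual Dobrushin coupling argument [LP].

**Lemma 5.** *Let $\pi_K(\sigma)\propto e^{K\cdot S(\sigma)}$, where $\|K\|_\infty\le1/(2D)$. Then $\operatorname{Var}_{\pi_K}(w\cdot S)\le2D|w|^2$ for all $w\in\mathbb R^E$.*

*Proof.* Consider the Markov chain that chooses a site $x$ uniformly and resamples its spin from the conditional law. Suppose two configurations differ only at $y$. Their conditional laws at $x\ne y$ differ in total variation by at most $\sum_{e:\,x,y\in V_e}|K_e|$. The sum of these bounds over $x\ne y$ is at most $1/2$. Updating $y$ removes the disagreement.

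One step can therefore be coupled with expected Hamming distance at most $1-1/(2|V|)$. So the transition operator contracts the Hamming–Lipschitz seminorm by this factor. The chain is reversible, and applying the contraction to nonconstant eigenfunctions gives a spectral gap of at least $1/(2|V|)$. Equivalently,
$$\operatorname{Var}_{\pi_K}f\le2\sum_x\mathbb E_{\pi_K}\operatorname{Var}_xf ,$$
where $\operatorname{Var}_x$ is the variance given all spins other than $\sigma_x$. For $f=w\cdot S$, Cauchy–Schwarz gives
$$\sum_x\operatorname{Var}_xf\le\sum_x\Big(\sum_{e:\,x\in V_e}|w_e|\Big)^2\le D|w|^2.\qquad\square$$

For Sections 3–5, fix
$$M=4\sqrt{\log n},\qquad \delta=\frac1{4DM},\qquad t_0=\Big(\frac{\delta}{2M}\Big)^2=(128D\log n)^{-2}.$$
Since $n\ge5$, we have $M\ge5$ and $\delta\le1/20$. Also $\log(4/t_0)=2R$. A union bound gives
$$\mathbb P(\|J\|_\infty>M-1)\le\mathbb P\big(\|J\|_\infty>3\sqrt{\log n}\big)\le n^{-3}. \tag{3}$$

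## 3. A covariance bound valid at every temperature

**Proposition 6.** *Let $\beta\in(0,\infty]$, $s\in[2^{-1/2},1]$ and $\|a\|_\infty\le\delta$. Put $Y=a+sJ$ and, given $Y$, sample $\sigma\sim\mu_Y$. Under the joint law of $(J,\sigma)$,*
$$\operatorname{Var}(w\cdot S)\le3D|w|^2\qquad\text{for all }w\in\mathbb R^E .$$

*Proof.* For each $y$, the measure $\mu_y$ converges to its zero-temperature version as $\beta\to\infty$. By dominated convergence, we may assume $\beta<\infty$.

*Step 1: change of gauge.* Let $p(y)$ be the $\mu_y$-probability of the all-plus configuration. The function
$$-\log p(y)=\log\sum_\tau e^{\beta H_y(\tau)}-\beta\,\lambda\cdot y$$
is smooth and convex. Since $H_y(\sigma\tau)=H_{yS(\sigma)}(\tau)$, we have $\mu_y(\sigma)=p(yS(\sigma))$.

Set $X=YS(\sigma)$ and $c=a/s^2$, so that $\|c\|_\infty\le2\delta$. For fixed $\sigma$, the map $y\mapsto yS(\sigma)$ preserves Lebesgue measure. The joint density of $(X,\sigma)$ is therefore proportional to
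$$p(x)\exp\Big(-\frac{|xS(\sigma)-a|^2}{2s^2}\Big)\ \propto\ p(x)\exp\Big(-\frac{|x|^2}{2s^2}+(cx)\cdot S(\sigma)\Big).$$
Thus, given $X=x$, the spins have law $\pi_{cx}$, which does not involve $\beta$. The density of $X$ is proportional to $e^{-W}$, where
$$W(x)=\frac{|x|^2}{2s^2}-\log p(x)-\log\sum_\sigma e^{(cx)\cdot S(\sigma)} .$$

*Step 2: convexity on a cube.* Let $\mathcal C=[-M,M]^E$, and let $\Gamma(x)$ be the covariance matrix of $S$ under $\pi_{cx}$. On $\mathcal C$ we have $\|cx\|_\infty\le2\delta M=1/(2D)$. Lemma 5 gives $\Gamma(x)\preceq2DI$ there. Hence, on $\mathcal C$,
$$\nabla^2W\succeq I-\operatorname{diag}(c)\,\Gamma\operatorname{diag}(c)\succeq(1-8D\delta^2)I\succeq\tfrac12I .$$

*Step 3: total variance.* Let $\phi(x)=\mathbb E[w\cdot S\mid X=x]$. On $\mathcal C$,
$$|\nabla\phi|=|\operatorname{diag}(c)\,\Gamma w|\le4D\delta|w|=|w|/M .$$
Condition on $X\in\mathcal C$. Lemma 5 bounds the variance given $X$, and Brascamp–Lieb bounds the variance of $\phi(X)$. Together they give
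$$\operatorname{Var}(w\cdot S\mid X\in\mathcal C)\le(2D+2M^{-2})|w|^2 .$$

Since $|X_e|=|Y_e|\le\delta+|J_e|$, inequality (3) gives $\mathbb P(X\notin\mathcal C)\le n^{-3}$. Let $\alpha=\mathbb E[w\cdot S\mid X\in\mathcal C]$. We always have $(w\cdot S-\alpha)^2\le4n|w|^2$. Therefore
$$\operatorname{Var}(w\cdot S)\le\mathbb E(w\cdot S-\alpha)^2\le(2D+2M^{-2}+4n^{-2})|w|^2\le3D|w|^2.\qquad\square$$

For $s$ as above, define the smooth map $\eta(a)=\mathbb E\langle S\rangle_{a+sJ}\in[-1,1]^E$. Differentiating the Gaussian density in a direction $z$ gives
$$w\cdot\partial_z\eta(a)=s^{-1}\operatorname{Cov}(w\cdot S,\;z\cdot J).$$
Apply Cauchy–Schwarz, using either Proposition 6 or the trivial bound $\operatorname{Var}(w\cdot S)\le n|w|^2$. In operator norm,
$$\|\nabla\eta(a)\|\le\sqrt{6D}\ \text{ if }\|a\|_\infty\le\delta,\qquad\quad \|\nabla\eta(a)\|\le\sqrt{2n}\ \text{ for all }a. \tag{4}$$

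We will combine these bounds with the representation
$$(J,J^t)\overset{d}=(\sqrt t\,\xi+sJ_1,\ \sqrt t\,\xi+sJ_2),\qquad s=\sqrt{1-t}, \tag{5}$$
where $\xi,J_1,J_2$ are independent standard Gaussian vectors. The event $\mathcal G=\{\|\xi\|_\infty\le M\}$ has probability at least $1-n^{-3}$. On $\mathcal G$, we have $\|\sqrt t\,\xi\|_\infty\le\delta/2$ for all $t\le t_0$.

## 4. Overlap concentration and normal approximation

### Proof of Theorem 3

Write $\psi(t)=\operatorname{Var}Q_t$.

*Step 1: the range $t\le t_0$.* Use (5). Let $A=\operatorname{diag}(\lambda_e^2)$ and $S'=S(\sigma')$, so that $nQ_t=S\cdot AS'$. Given $\xi$, the vectors $S$ and $S'$ are independent. Each has the law in Proposition 6 with $a=\sqrt t\,\xi$, and has mean $\eta=\eta(\sqrt t\,\xi)$.

On $\mathcal G$, condition further on $S'$ and apply the proposition twice:
$$\operatorname{Var}(nQ_t\mid\xi)\le3D\,\mathbb E\big[|AS'|^2\mid\xi\big]+3D|A\eta|^2\le6Dn .$$
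Off $\mathcal G$, this conditional variance is at most $n^2$.

The conditional mean $\eta\cdot A\eta$ has gradient $2\sqrt t\,(\nabla\eta)^{\mathsf T}A\eta$ with respect to $\xi$. By (4), the squared norm of this gradient is at most $24tDn$ on $\mathcal G$ and at most $8tn^2$ everywhere. The Gaussian Poincaré inequality now gives
$$n^2\psi(t)\le6Dn+24t_0Dn+(1+8t_0)/n\le7Dn .$$
Thus $\psi\le7D/n$ on $[0,t_0]$.

*Step 2: analytic continuation.* We have
$$\mathbb EQ_t=\frac1n\sum_e\lambda_e^2\,\mathbb E\big[\langle\sigma_e\rangle_J\langle\sigma_e\rangle_{J^t}\big],$$
$$\mathbb EQ_t^2=\frac1{n^2}\sum_{e,f}\lambda_e^2\lambda_f^2\,\mathbb E\big[\langle\sigma_e\sigma_f\rangle_J\langle\sigma_e\sigma_f\rangle_{J^t}\big].$$
By (2), both are power series in $t$ with nonnegative coefficients summing to at most $1$. So $\psi$ extends holomorphically to the unit disc and continuously to its closure, with $|\psi|\le2$.

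Put $z(\zeta)=\frac{t_0}4(2+\zeta+\zeta^{-1})$, and choose $\rho>1$ with $z(\rho)=1$. The map $z$ sends the unit circle onto $[0,t_0]$. It sends the annulus $1\le|\zeta|<\rho$ into the open unit disc. Hence $|\psi\circ z|/2$ is at most $\varepsilon:=4D/n<1$ on $|\zeta|=1$, and at most $1$ on $|\zeta|=\rho$.

For $t\in[t_0,1)$, write $t=z(r)$ with $1\le r<\rho$. Hadamard's three-circles theorem gives
$$\psi(t)\le2\,\varepsilon^{\log(\rho/r)/\log\rho}.$$
Since $z(r)/r$ is decreasing, $\rho/r\ge1/t$. Since $1=z(\rho)\ge t_0\rho/4$, we have $\log\rho\le2R$. Therefore
$$\psi(t)\le2\,\varepsilon^{\log(1/t)/(2R)}=2t^\kappa .\qquad\square$$

### Proof of Theorem 2

Let $Z=(F-\mathbb EF)/\sqrt{\operatorname{Var}F}$ and
$$T=n\int_0^1\mathbb E[Q_t\mid J]\,dt=\int_0^1\mathbb E[\nabla F(J)\cdot\nabla F(J^t)\mid J]\,dt .$$
By (1), $\mathbb ET=\operatorname{Var}F$. Also by (1), for a solution $\phi$ of Stein's equation,
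$$\mathbb E[Z\phi(Z)]=\mathbb E[\phi'(Z)T]/\operatorname{Var}F .$$
Continuous test functions with values in $[0,1]$ determine the total variation distance, so
$$d_{\rm TV}(Z,\mathcal N(0,1))\le\frac{2\,\mathbb E|T-\mathbb ET|}{\operatorname{Var}F}\le\frac{2n}{\operatorname{Var}F}\int_0^1\sqrt{\psi(t)}\,dt .$$
By Theorem 3, the integral is at most $\sqrt{7D/n}+2\sqrt2/\kappa$. This is at most $6/\kappa$, because $\kappa\le\frac12\log(n/D)\le\sqrt{n/D}$. The first assertion follows.

The Poincaré inequality gives $\operatorname{Var}F\le n$. For the lower bound, Gaussian integration by parts, convexity and $F(0)=0$ give
$$\operatorname{Cov}(F,|J|^2)=\mathbb E[J\cdot\nabla F(J)]\ge\mathbb EF .$$
By Jensen's inequality, $\mathbb EF$ does not increase if all couplings other than the $k$ given ones are set to zero. The resulting model is a product of $k$ one-bond models, so $\mathbb EF\ge kb_\beta$. Since $\operatorname{Var}|J|^2=2n$, Cauchy–Schwarz gives $\operatorname{Var}F\ge k^2b_\beta^2/(2n)$.

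Finally, each support meets at most $D$ supports, counting itself. A greedy choice therefore gives $k\ge n/D$. $\square$

## 5. Deleting bonds: proof of Theorem 4

Let $G=F-F'$ and $\chi(t)=\mathbb E[\nabla G(J)\cdot\nabla G(J^t)]$. By (1), $\operatorname{Var}G=\int_0^1\chi$. By (2), $\chi$ is a power series with nonnegative coefficients, and $\chi(1)\le4n$.

*Step 1: a bound at $t_0$.* Put $s=\sqrt{1-t_0}$ and $g(a)=\mathbb EG(a+sJ)$. We have
$$|G(y)|\le\sum_e|\lambda_e-\lambda'_e||y_e|,\qquad \nabla g=\lambda\eta-\lambda'\eta',$$
where $\eta,\eta'$ are the maps of Section 3 for the two models. So on the cube $\|a\|_\infty\le\delta$, using (4),
$$|g|\le m\big(\delta+\sqrt{2/\pi}\big)\le m,\qquad\|\nabla g\|_\infty\le2,\qquad\|\nabla^2g\|\le2\sqrt{6D}\le5D .$$

Take $\|a\|_\infty\le\delta/2$, and set $w=\nabla g(a)$ and $h=\delta/4$. The segment from $a$ to $a+hw$ stays in the cube. Taylor's formula gives
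$$2m\ge g(a+hw)-g(a)\ge h|w|^2\Big(1-\frac{5Dh}2\Big)\ge\frac h2|w|^2 .$$
Thus $|\nabla g(a)|^2\le16m/\delta$. For arbitrary $a$ we have $|\nabla g(a)|^2\le4n$. By (5),
$$\chi(t_0)=\mathbb E|\nabla g(\sqrt{t_0}\,\xi)|^2\le16m/\delta+4n^{-2}\le17m/\delta .$$
In particular, $t_0\chi(t_0)\le17m\delta/(4M^2)\le m$.

*Step 2: interpolation.* Since $\chi$ is increasing,
$$\int_0^{t_0}\chi\le m\le\frac{4n}{\log(4n/m)} .$$
For $\theta\in[0,1]$, Hölder's inequality applied to the power series gives $\chi(t_0^\theta)\le\chi(t_0)^\theta\chi(1)^{1-\theta}$. Substituting $t=t_0^\theta$,
$$\int_{t_0}^1\chi\le\log(1/t_0)\int_0^1m^\theta(4n)^{1-\theta}\,d\theta\le\frac{4n\log(1/t_0)}{\log(4n/m)} .$$
Add the two bounds and use $1+\log(1/t_0)\le2R$. $\square$

## 6. The lattice: proof of Theorem 1

In this section $C$ depends only on $d$, and $\operatorname{sd}$ denotes standard deviation, which is a seminorm. For each boundary condition we may take $D=4d$. A cube of side $L\ge256$ has $L^d/2\le n\le2dL^d$ and $n>4D$. The function $\omega$ is decreasing on $[16,\infty)$.

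### (a) Approximation by a stationary sum

Fix $z\in\{0,\dots,\ell-1\}^d$. Call the sets $z+ry+\{0,\dots,r-1\}^d$, $y\in\mathbb Z^d$, the *$r$-blocks*. For $\Omega\subset\mathbb Z^d$, let $U_r(\Omega)$ be the sum of $F_B$ over the $r$-blocks $B\subset\Omega$. Its terms are independent and identically distributed. We claim that
$$\operatorname{sd}\big(F_L-U_\ell(\Lambda_L)\big)\le CL^{d/2}\omega(\ell). \tag{6}$$

Put $\ell_j=\ell^{2^j}$, so that the partitions into $\ell_j$-blocks are nested. Let $k$ be the largest index with $\ell_k\le\sqrt L$. Then $\ell_k>L^{1/4}$. Let $\Omega$ be the union of the $\ell_k$-blocks contained in $\Lambda_L$. We have $|\Lambda_L\setminus\Omega|\le CL^{d-1/2}$.

*The largest scale.* Set to zero the weights of all boundary bonds and of all bonds not inside one of these blocks. This turns $F_L$ into $U_{\ell_k}(\Omega)$ and changes at most $\min(n,CL^{d-1/4})$ weights. Theorem 4 gives
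$$\operatorname{sd}\big(F_L-U_{\ell_k}(\Omega)\big)\le CL^{d/2}\omega(L).$$

*Intermediate scales.* Let $0\le j<k$. Cutting an $\ell_{j+1}$-block $B$ into $\ell_j$-blocks deletes at most $d\ell_{j+1}^d/\ell_j$ bonds. Theorem 4, applied inside $B$, gives
$$\operatorname{Var}\big(F_B-U_{\ell_j}(B)\big)\le C|B|\,\omega(\ell_j)^2 .$$
These differences are independent for different blocks $B$. Hence
$$\operatorname{sd}\big(U_{\ell_{j+1}}(\Omega)-U_{\ell_j}(\Omega)\big)\le CL^{d/2}\omega(\ell_j).$$

*The remaining strip.* The Poincaré inequality gives
$$\operatorname{Var}\big(U_\ell(\Lambda_L)-U_\ell(\Omega)\big)\le d\,|\Lambda_L\setminus\Omega|\le CL^d\omega(L)^2 .$$

We have $\omega(L)\le\omega(\ell)$ and $\omega(\ell_j)^2\le(1+j)2^{-j}\omega(\ell)^2$. Adding the standard deviations proves (6). Every cube of side $\ell$ is an $\ell$-block for exactly one $z$, so averaging (6) over $z$ proves (a).

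### (b) The limiting variance

Let $s_\ell=\ell^{-d/2}\operatorname{sd}(F_B)\le\sqrt d$, where $B$ is a cube of side $\ell$. The $\ell$-blocks in $\Lambda_L$ cover a fraction $1-O(\ell/L)$ of it. By independence and (6),
$$|L^{-d/2}\operatorname{sd}(F_L)-s_\ell|\le C\omega(\ell)\qquad(16\le\ell\le\sqrt L). \tag{7}$$
Using one large $L$ for two values of $\ell$ shows that $(s_\ell)$ is Cauchy. Call its limit $\sqrt v$. It does not depend on the boundary conditions, and $|s_\ell-\sqrt v|\le C\omega(\ell)$. Taking $\ell=\lfloor\sqrt L\rfloor$ in (7) gives the stated rate. Theorem 2 gives $v\ge b_\beta^2/C>0$.

To identify $v$, take periodic conditions. For square-integrable functions of the couplings of $\mathbb Z^d$, define the Hilbert norm
$$\|f\|_*^2=\int_0^1\mathbb E[f(J)f(J^t)]\,dt=\sum_{k\ge0}\frac{\|f^{(k)}\|_2^2}{k+1}.$$
It is invariant under permutations of the couplings. Formula (1) reads $\operatorname{Var}G=\sum_{x,i}\|\partial_{x,i}G\|_*^2$, where $\partial_{x,i}=\partial/\partial J_{x,i}$. Put $u_L=\partial_{0,1}F_L=\langle\sigma_0\sigma_{\mathbf e_1}\rangle_J$. By the symmetries of the torus,
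$$L^{-d}\operatorname{Var}F_L=d\,\|u_L\|_*^2 . \tag{8}$$

By (6), with $B$ running over the $\ell$-blocks in $\Lambda_L$,
$$\sum_B\sum_{x\in B}\|\partial_{x,1}F_L-\partial_{x,1}F_B\|_*^2\le CL^d\omega(\ell)^2 .$$
Translate the torus by $-x$. Since $B-x\subset\Lambda_L$, the summand equals $\|u_L-\partial_{0,1}F_{B-x}\|_*^2$. As $x$ runs over $B$, the set $B-x$ runs once over all cubes $B'$ of side $\ell$ that contain $0$. There are at least $L^d/C$ summands, so convexity gives
$$\Big\|u_L-\ell^{-d}\sum_{B'\ni0}\partial_{0,1}F_{B'}\Big\|_*\le C\omega(\ell).$$

The subtracted function does not depend on $L$. Hence $(u_L)$ is Cauchy for $\|\cdot\|_*$, and each of its chaos components converges in $L^2$. Since $\|u_L\|_2\le1$, the limits are the components of some $u\in L^2$, and $u_L\to u$ both weakly in $L^2$ and in $\|\cdot\|_*$. Now (8) gives $v=d\|u\|_*^2$.

### (c) The central limit theorem

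For fixed $\ell$, the classical CLT shows that the centered sum $L^{-d/2}\big(U_\ell(\Lambda_L)-\mathbb EU_\ell(\Lambda_L)\big)$ converges in law to $\mathcal N(0,s_\ell^2)$. By (6), it is within $C\omega(\ell)$ of $Z_L$ in $L^2$. Letting $\ell\to\infty$ proves that $Z_L$ converges in law to $\mathcal N(0,v)$.

The total variation bound follows from Theorem 2, because $n/\operatorname{Var}F_L\le2D^2/b_\beta^2$ and $1/\kappa\le C\log\log L/\log L$.

### (d) The almost sure central limit theorem

Let $f$ be bounded and Lipschitz, and let $256\le\ell\le L$. The variable $F_\ell$ depends on at most $2d\ell^d$ couplings. All partial derivatives of $F_\ell$ and $F_L$ are bounded by $1$. So (1) gives
$$|\operatorname{Cov}(f(Z_\ell),f(Z_L))|\le2d\operatorname{Lip}(f)^2(\ell/L)^{d/2}.$$
Consequently $A_N=\frac1{\log N}\sum_{L=256}^Nf(Z_L)/L$ has variance $O(1/\log N)$. By (c), its mean tends to $\int f\,d\mathcal N(0,v)$.

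Chebyshev's inequality and the Borel–Cantelli lemma give almost sure convergence of $A_N$ along $N_k=\lceil e^{k^2}\rceil$. Since $f$ is bounded and $\log N_{k+1}/\log N_k\to1$, the whole sequence converges. Applying this to a countable convergence-determining family of functions $f$ completes the proof. $\square$
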